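\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage{thmtools,thm-restate}
\usepackage{mdframed}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\threesum}{$\mathsf{3SUM}$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Orthogonal Range Searching in Linear Space\\ and Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In orthogonal range searching we store $n$ points of $\R^d$ so that the points inside a query box can be counted, summed or reported. Range trees do this in polylogarithmic time, using $O(n\log^{d-1}n)$ space. In the plane, the space has been linear since the 1980s. For $d\ge3$, the known structures with polylogarithmic query time use superlinear space, and the known linear-space structures have query time $n^{\Omega(1)}$. Can a single structure have both linear space and polylogarithmic query time?

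We show that it can, in every fixed dimension. With $O(n)$ words we answer counting and semigroup queries in $O(\log^{4d-3}n\,(\log\log n)^4)$ worst-case time, and we report at polylogarithmic cost per point. More generally, we give a tradeoff for an index of $O(n/s)$ words that accesses the input only through comparisons. As a consequence, polylogarithmic query time is possible in place, storing nothing but a permutation of the points. A linear-size index also gives query time $n^{o(1)}$ whenever $d=o(\log n)$. The proof adapts the combination of heavy hitters, random partitions and function inversion that Kirkpatrick, Kuszmaul, Mathialagan and Vassilevska Williams used for preprocessed \threesum{}.
\end{abstract}

\section{Introduction}
Orthogonal range searching is among the oldest and most widely used problems in computational geometry (see the survey \cite{Aga17}). We preprocess a set $P$ of $n$ points in $\R^d$. A query is an axis-parallel box $B$, and it comes in three standard forms:
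\begin{itemize}
\item {\bf Counting:} return $|P\cap B|$.
\item {\bf Semigroup sum:} every point has a weight in a commutative semigroup, and we return the total weight of $P\cap B$. Range maximum is an example.
\item {\bf Reporting:} list the $k$ points of $P\cap B$.
\end{itemize}
The two main resources are space and query time. Table~\ref{tab:results} collects the bounds for counting.

\begin{table}[h!]
\centering
\begin{tabular}{||c|c|c|c||}
\hline
Reference & Query & Space & Linear space\\
\hline\hline
\cite{Ben75,LW77} & $n^{1-1/d}$ & $n$ & YES\\
\hline
\cite{BM80} & $n^{\eps}$ & $n$ & YES\\
\hline
\cite{Lue78,Ben80} & $\log^{d}n$ & $n\log^{d-1}n$ & NO\\
\hline
\cite{Cha88} & $\log^{d-1}n$ & $n\log^{d-2}n$ & NO\\
\hline
\cite{JMS04} & $(\log n/\log\log n)^{d-1}$ & $n(\log n/\log\log n)^{d-2}$ & NO\\
\hline
{\bf This work} & $\log^{4d-3}n\,(\log\log n)^4$ & $n$ & YES\\
 & $\log^{4d+1}n\,(\log\log n)^4$ & in place & YES\\
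\hline
\end{tabular}
\caption{Range counting for fixed $d\ge3$ and fixed $\eps>0$. Space is in words, and constant factors are omitted.}
\label{tab:results}
\end{table}

Bentley's $k$-d tree \cite{Ben75} has linear size and answers queries in $O(n^{1-1/d})$ time \cite{LW77}. The multilevel method of Bentley and Maurer \cite{BM80} lowers this to $O(n^\eps)$. The range tree \cite{Lue78,Ben80} reaches polylogarithmic time by storing each point about $\log^{d-1}n$ times.

Chazelle \cite{Cha88} compressed the planar range tree to $O(n)$ words on the RAM, keeping polylogarithmic time for all three kinds of query. This saves one logarithmic factor of space, and every further dimension still costs about one. The later bounds of J\'aJ\'a, Mortensen and Shi \cite{JMS04} for counting, and the $O(n\log^{d-2+\eps}n)$ space of Chan, Larsen and P\u{a}tra\c{s}cu \cite{CLP11} for reporting, follow the same pattern. On a pointer machine, reporting in $\log^{O(1)}n+O(k)$ time requires $\Omega(n(\log n/\log\log n)^{d-1})$ space \cite{Cha90a}. That bound does not cover counting, the RAM, or a polylogarithmic cost per reported point.

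Thus, already for $d=3$, the linear-space structures above all need {\bf polynomial time} per query.

\begin{center}
{\em Can orthogonal range queries in three or more dimensions be answered\\ in {\bf polylogarithmic time} with {\bf linear space}?}
\end{center}

They can.

\begin{theorem}\label{thm:linear}
Fix $d$. Any $n$ points in $\R^d$ can be preprocessed in $O(n\log^dn\log\log n)$ expected time into $O(n)$ words, so that counting and semigroup queries take $O(\log^{4d-3}n\,(\log\log n)^4)$ time. Reporting takes an additional $O(\log^{2d-1}n\,(\log\log n)^3)$ time per reported point.
\end{theorem}

This is one point on a tradeoff in which the input stays in a read-only array and we add a small \emph{index}. Here the dimension may grow with $n$. Put
\[
\Lambda\coloneqq\sum_{i=0}^{d-1}\binom{\lceil\log n\rceil}{i},
\]
so that $\Lambda=\Theta(\log^{d-1}n)$ for fixed $d$.

\begin{restatable}{theorem}{Tradeoff}\label{thm:main}
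Let $n$ be sufficiently large, let $1\le d\le\log n$, and let $s\ge1$ satisfy $s\Lambda\le n^{1/11}$. Given $n$ points of $\R^d$ in a read-only array, one can build an index of $O(n/s)$ words that answers counting and semigroup queries in time
\[
O\big(4^d\,s^3\Lambda^4\,\log^4(2s\Lambda)\,\log n\big).
\]
Reporting takes an additional $O(s^2\Lambda^2\log^3(2s\Lambda)\log n)$ time per reported point. The index is built in $O(n\Lambda\log(2s\Lambda)\log n)$ expected time with $O(n)$ words of working space. Coordinates are only compared, and the hidden constants are absolute.
\end{restatable}

We draw two further consequences. The first concerns in-place structures. Those known to us, such as a $k$-d tree laid out in an array (see \cite{BCC04}), have polynomial query time even in the plane.

\begin{cor}\label{cor:inplace}
Fix $d$. Any $n$ distinct points of $\R^d$ can be arranged in an array of length $n$ so that, with nothing else stored, counting takes $O(\log^{4d+1}n\,(\log\log n)^4)$ time. Reporting takes an additional $O(\log^{2d+2}n\,(\log\log n)^3)$ time per point. A query uses $O(\log^dn\log\log n)$ words of scratch space.
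\end{cor}

The second concerns dimension $\Theta(\log n)$, where a range tree exceeds linear size by a polynomial factor (see \cite{Chan19} for this regime).

\begin{cor}\label{cor:highdim}
Let $0<\delta\le1/100$ and $d\le\delta\log n$. An index of $O(n)$ words answers counting and semigroup queries in $n^{O(\delta\log(1/\delta))}\cdot O(\log^5n)$ time. In particular, the query time is $n^{o(1)}$ when $d=o(\log n)$.
\end{cor}

Randomness affects only the preprocessing time. Every answer is correct, and the space and query bounds hold in the worst case, so the queries may be chosen adaptively.

\subsection{Technical Overview}
We keep the upper part of a range tree and recompute its lower part on demand.

\paragraph{Prior work on preprocessed \threesum{}.}
Our starting point is the data structure of Kirkpatrick, Kuszmaul, Mathialagan and Vassilevska Williams \cite{KKMV26}. They must decide whether a target $c$ equals $a+b$, where $a$ and $b$ come from subsets that are revealed only at query time. Targets with many representations are few, so information about them can be stored. For any other target, they recover \emph{all} of its representations and test each one against the query. To do so they split the domain at random, which separates the representations of a target from one another, and they run function inversion on every part.

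\paragraph{Prior work on function inversion.}
Hellman \cite{Hel80} showed how to invert a random function on $N$ elements with about $N/t$ words and $t^2$ evaluations. Fiat and Naor \cite{FN99} made this rigorous, and extended it to all functions with about $t^3$ evaluations. McCauley \cite{McC24} used inversion to replace the stored buckets of a near neighbor structure. Bibbens, Borevitz and McCauley \cite{BBM26} used it to shrink text indexes for mismatches, which are also polylogarithmically larger than their input. Kuszmaul and Kuszmaul \cite{KK26} study inversion for small $t$. Dinur, Golovnev, Yan and Zhu \cite{DGYZ26} study the listing of all preimages, also by random partitions, and such listing has been applied to range reporting.

The closest earlier work is that of Aronov, Cardinal, Dallant and Iacono \cite{ACDI24}, and the idea of answering box queries by inversion is theirs. They consider $N$ integer points that are given implicitly by a function. For fixed $d$ and $0<\alpha<1$, they find a point in a box in $\widetilde O(N^\alpha)$ time with $\widetilde O(N^{1-\alpha/3})$ space, and they also treat counting and reporting. The bounds in \cite{ACDI24,DGYZ26} suppress polylogarithmic factors, which are the whole issue here. We expect that those arguments, rerun with a polylogarithmic saving, would give some polylogarithmic bound for integer points in fixed dimension, although we have not seen this stated. Theorem~\ref{thm:main} gives explicit bounds. It also covers semigroup sums, growing dimension, and real coordinates that can only be compared. The last of these is what the in-place result for real points needs.

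\paragraph{Our techniques.}
We cut off a range tree at the nodes that hold about $t$ points. What remains can be viewed as a union of at most $\Lambda$ different $k$-d trees, each of which partitions $P$ into buckets of at most $t$ points. The nodes above the buckets are our heavy hitters. There are $O(n\Lambda/t)$ of them, so we can store their splitting points and their sums. A query is answered from these sums, except in at most $4^d\Lambda$ buckets, which it may cut in an arbitrary way.

Storing the contents of the buckets would take up to $n\Lambda$ words. However, the stored splitting points tell us in $O(\log n)$ comparisons which bucket of a given tree contains a given point. A bucket is therefore the preimage of a value under an easily computed function, and every preimage has size at most $t$. As in \cite{KKMV26}, we split the points at random into $t$ classes, and invert once per class. This lists a bucket with about $t^3$ evaluations and about $n/t$ words per tree. Choosing $t$ slightly above $\Lambda$ gives linear space and query time about $\Lambda^4$. Since logarithmic factors matter, we prove the inversion bound from scratch.

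\section{Preliminaries}
We write $\Z_n=\{0,\dots,n-1\}$, and $\log$ is the base-2 logarithm. We work on a word RAM with $\Theta(\log n)$-bit words and constant-time arithmetic, including multiplication and division. A coordinate of an input point can be compared in constant time with the same coordinate of another point, or with a side of the query box. A semigroup element occupies $O(1)$ words, and two elements are added in constant time. We adjoin an identity to serve as the empty sum. Counting is the case of unit weights.

We identify a point with its position $x\in\Z_n$ in the input array. The order $<_i$ compares points by their $i$-th coordinate and breaks ties by position. A query box is $B=I_1\times\dots\times I_d$, where the $I_i$ are closed and possibly unbounded intervals.

\subsection{Inequalities}
We need two standard bounds.

\begin{lemma}[Markov's inequality]\label{lm:markov}
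If $X\ge0$ is a random variable with mean at most $\mu>0$, then $\Pr[X>2\mu]\le1/2$.
\end{lemma}

\begin{lemma}[Binomial sums]\label{lm:entropy}
For an integer $M\ge1$ and $0<\delta\le1/2$, we have $\sum_{i\le\delta M}\binom Mi\le2^{h(\delta)M}$, where $h(\delta)=-\delta\log\delta-(1-\delta)\log(1-\delta)$.
\end{lemma}

\subsection{Range Searching Techniques}
\paragraph{Median splits.}
To \emph{split} a set $Q$ along axis $i$ is to divide it into its first $\lceil|Q|/2\rceil$ points in the order $<_i$, called the \emph{lower half}, and the remaining points, called the \emph{upper half}. By induction, a set obtained from $P$ by $j$ splits, along any axes, has $\lfloor n/2^j\rfloor$ or $\lceil n/2^j\rceil$ points.

The \emph{$i$-span} of a nonempty set is the smallest closed interval containing its $i$-th coordinates. The set \emph{crosses} $I_i$ if its $i$-span meets $I_i$ and is not contained in $I_i$. The following observation underlies every range tree.

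\begin{lemma}\label{lm:cross}
If a set is divided into consecutive segments of the order $<_i$, then at most two of the segments cross $I_i$.
\end{lemma}
\begin{proof}
Let $I_i$ have endpoints $\alpha\le\beta$. A crossing segment contains either a coordinate $<\alpha$ and a coordinate $\ge\alpha$, or a coordinate $\le\beta$ and a coordinate $>\beta$. The segments are consecutive, so each alternative holds for at most one of them.
\end{proof}

\subsection{Function Inversion Techniques}
\paragraph{Hashing for short walks.}
Hellman's method follows walks defined by a random function, which we cannot afford to store. Our analysis will look at only two short walks at a time, so the following substitute suffices. It is a simple version of known constructions \cite{Sie04,DW03,PP08}.

\begin{lemma}\label{lm:hash}
Let $U\le n^3$ and $R\le n^2$ be positive integers. There is a random function $g:\Z_U\to\Z_R$ that is stored in $O(\sqrt n)$ words, sampled in $O(\sqrt n)$ expected time, and evaluated in $O(1)$ time, with the following property. Suppose an algorithm evaluates $g$ on at most $n^{1/8}$ adaptively chosen arguments. Then its acceptance probability changes by at most $n^{-3}$ when $g$ is replaced by a uniformly random function.
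\end{lemma}
\begin{proof}
Let $M=\lceil\sqrt n\rceil$. Draw $\pi_1,\dots,\pi_{12}:\Z_U\to\Z_M$ independently from the Carter--Wegman family \cite{CW79}, in which two distinct keys collide with probability at most $1/M$. Draw independent uniformly random arrays $T_1,\dots,T_{12}:\Z_M\to\Z_R$, and set
\[
g(u)=\sum_{j=1}^{12}T_j[\pi_j(u)]\bmod R.
\]
Fix a set $X$ of at most $n^{1/8}$ keys. Each $\pi_j$ fails to be injective on $X$ with probability at most $|X|^2/M\le n^{-1/4}$. So with probability at least $1-n^{-3}$, some $\pi_j$ is injective on $X$. For every such choice of $\pi_1,\dots,\pi_{12}$, the restriction of $g$ to $X$ is uniform. Hence each assignment of values to $X$ has probability at least $(1-n^{-3})R^{-|X|}$.

Now fix the coins of the algorithm. Each leaf of its decision tree corresponds to such an assignment. It is therefore reached with at least $1-n^{-3}$ times the probability that it has under a uniformly random function. Summing over the accepting leaves, and separately over the rejecting leaves, proves the lemma.
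\end{proof}

\section{Range Searching with a Small Index}
This section proves the tradeoff, which we restate.

\Tradeoff*

Throughout, $t$ is an integer with $2\le t\le n^{1/10}$, to be chosen in Section~\ref{sec:together}. Let $H=\lceil\log(n/t)\rceil$, so that $n/t\le2^H<2n/t\le n$.

\subsection{Heavy Nodes}\label{sec:heavy}
We index the nodes of the range tree by the axes along which they were split.

\begin{definition}[Schedules and nodes]
A \emph{schedule} is a sequence $\sigma=(\sigma_1,\dots,\sigma_j)$ of axes in $\{1,\dots,d\}$, with $0\le j\le H$, that starts with $1$ if it is nonempty, and in which each entry exceeds the previous one by $0$ or $1$. It is \emph{complete} if $j=H$.

A \emph{node} is a pair $v=(\sigma,b)$ with $b\in\{0,1\}^j$. Its set $P_v$ is obtained from $P$ by splitting along $\sigma_1,\dots,\sigma_j$ in turn, keeping the lower half at step $\ell$ if $b_\ell=0$ and the upper half otherwise. If $\sigma i$ is a schedule, then $(\sigma i,b0)$ and $(\sigma i,b1)$ are the \emph{$i$-children} of $v$. The node is \emph{light} if $j=H$, and \emph{heavy} otherwise.
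\end{definition}

The nodes form a tree whose root has the empty schedule, and every node has at most four children. Since $t/2<n/2^H\le t$, a light node has between $t/3$ and $t$ points.

A complete schedule is determined by the steps at which its axis increases. So the number of complete schedules is
\[
L=\sum_{i=0}^{d-1}\binom{H-1}{i}\le\Lambda.
\]
Each shorter length also has at most $L$ schedules, because a schedule can be extended by repeating its last axis. The number of nodes is thus at most $2^{H+1}L<4nL/t$.

\begin{mdframed}
\begin{description}
\item[Preprocessing:] For every node $v$, store pointers to its children and the total weight of $P_v$. If $v$ is not the root and its schedule ends with $i$, also store the positions of the first and last points of $P_v$ in the order $<_i$. The sets $P_v$ are not stored.
\end{description}
\end{mdframed}

This takes $O(nL/t)$ words. We build the tree depth first, using linear-time selection for the splits. The nodes of any one schedule partition $P$, so the time is $O(nLH)$. The sets halve along each branch, so $O(n)$ words of working space suffice.

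\begin{mdframed}
\begin{description}
\item[Query:] Call $\Search(\text{root},1)$. The procedure $\Search(v,i)$ applies the first of the following rules that fits.
\begin{enumerate}
\item If $i=d+1$, add the stored weight of $P_v$ to the answer.
\item If $v$ is light, list $P_v$ as in Section~\ref{sec:light}, and add the weights of those points that lie in $B$.
\item Otherwise, consider each of the two $i$-children $u$ of $v$. If the $i$-span of $P_u$ is contained in $I_i$, call $\Search(u,i+1)$. If $P_u$ crosses $I_i$, call $\Search(u,i)$. In the remaining case, skip $u$.
\end{enumerate}
\end{description}
\end{mdframed}

In a call below the root, $i$ equals the last axis of the schedule of $v$ or exceeds it by one. So the $i$-children required in rule~3 exist, and their $i$-spans are given by their stored first and last points. The next two claims give the correctness and the cost of the search.

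\begin{claim}\label{cl:correct}
The search adds the weight of each point of $P\cap B$ exactly once, and adds no other weight.
\end{claim}
\begin{proof}
In every call $\Search(v,i)$, all points of $P_v$ satisfy the constraints $I_1,\dots,I_{i-1}$. This holds at the root, and rule~3 preserves it. We show by induction from the leaves that such a call accounts exactly for $P_v\cap B$. In rule~1 we have $P_v\subseteq B$. Rule~2 tests every point. In rule~3 the two children partition $P_v$, and a skipped child contains no point of $B$.
\end{proof}

\begin{claim}\label{cl:calls}
For each schedule $\sigma$, at most $4^d$ calls are made on nodes with schedule $\sigma$.
\end{claim}
\begin{proof}
A node is called only from a call on its parent, so each node is called at most once. We show by induction on $i$ that a schedule with last axis $i$ has at most $4^i$ called nodes. The empty schedule serves as the case $i=0$.

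Write $\sigma$ as a schedule $\tau$ followed by $\ell\ge1$ copies of $i$, where $\tau$ ends with $i-1$, or is empty if $i=1$. Every called node with schedule $\sigma$ descends from a called node $v$ with schedule $\tau$. It suffices to show that each such $v$ has at most four called descendants with schedule $\sigma$.

For $\ell=1$ it has only two such descendants. For $\ell\ge2$, a called descendant has a parent that was called with parameter $i$. The schedule of that parent ends with $i$, so the parent crosses $I_i$. The possible parents arise from $v$ by $\ell-1$ splits along axis $i$, so they divide $P_v$ into consecutive segments of $<_i$. By Lemma~\ref{lm:cross} at most two of them cross $I_i$, and each has two $i$-children.
\end{proof}

In particular, a query makes at most $4^dL(H+1)$ calls and applies rule~2 at most $4^dL$ times.

\subsection{Light Nodes}\label{sec:light}
It remains to list the points of a light node. Fix a complete schedule $\sigma$. Define $f:\Z_n\to\Z_n$ by letting $f(x)$ be the string $b$, read as an integer, for which $x\in P_{(\sigma,b)}$. To evaluate $f(x)$ we follow $\sigma$ down from the root, at each step comparing $x$ with the stored last point of the lower child. This takes $O(\log n)$ time. The light nodes of $\sigma$ are the nonempty preimages of $f$, and
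\[
|f^{-1}(y)|\le t\qquad\text{for all }y.
\]

We build one listing structure for each complete schedule. It holds $\sigma$ as a string of $H-1$ bits, and each light node $(\sigma,b)$ stores $b$ and a pointer to it. Set
\[
m=\left\lfloor\frac{n}{8(t+1)^2}\right\rfloor,\qquad K=\lceil72\,t\ln t\rceil .
\]

\begin{mdframed}
\begin{description}
\item[Preprocessing:] Build $K$ independent \emph{tables}. For one table, draw $g:\Z_{n+nt}\to\Z_{nt}$ from Lemma~\ref{lm:hash}, and for $x,y\in\Z_n$ and $c\in\Z_t$ define
\[
a(x)=g(x)\bmod t,\qquad r(y,c)=g(n+yt+c)\bmod n .
\]
We call $a(x)$ the \emph{class} of $x$ and $\lambda(x)=(f(x),a(x))$ its \emph{label}. Let $\varphi(x)=r(\lambda(x))$.

Choose $m$ independent uniform starting points in $\Z_n$. From each starting point $x_0$, form the \emph{chain} $x_0,\dots,x_t$ with $x_{j+1}=\varphi(x_j)$. A chain is \emph{clean} if its $t+1$ labels are distinct and none of them occurs on another chain of the table. Store $g$, and store the pairs $(x_t,x_0)$ of the clean chains, sorted by their \emph{endpoints} $x_t$.

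A point is \emph{covered} if it is one of $x_0,\dots,x_{t-1}$ on a clean chain of some table. If more than $2n/t$ points are uncovered, start again. Otherwise store the pairs $(f(x),x)$ of the uncovered points in sorted order.
\end{description}
\end{mdframed}

Each table takes $O(m+\sqrt n)=O(n/t^2)$ words, because $t^2\le\sqrt n$. The structure therefore takes $O(n\log t/t)$ words. The chains of a table have $O(n/t)$ points in total, and we find the clean chains by sorting their labels. So one attempt takes $O(n\log t\log n)$ time and $O(n)$ words of working space.

\begin{mdframed}
\begin{description}
\item[Query:] To list $f^{-1}(y)$, first find its uncovered points by binary search. Then do the following for every table and every class $c\in\Z_t$. Compute $z_1=r(y,c)$, $z_2=\varphi(z_1)$, and so on up to $z_t$, stopping at the first $z_j$ that is a stored endpoint of this table. If there is one, regenerate its chain from the stored starting point, and collect the points $x$ on it with $f(x)=y$. Return the collected points and the uncovered ones, without repetitions.
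\end{description}
\end{mdframed}

There are $Kt$ walks. Each regenerates at most one chain, and so takes $O(t)$ steps. A step costs $O(\log n)$ time for evaluating $f$, searching the endpoints, and updating a balanced search tree of the at most $t$ points found so far. A query thus takes $O(t^3\log t\log n)$ time in the worst case, with $O(t)$ words of scratch space.

We first check that the query is correct for every outcome of the random choices.

\begin{claim}\label{cl:list}
The query returns exactly $f^{-1}(y)$.
\end{claim}
\begin{proof}
Every returned point has $f(x)=y$, and the uncovered points of $f^{-1}(y)$ are found directly. Suppose $f(x)=y$ and $x=x_j$ on a clean chain $x_0,\dots,x_t$, with $j<t$. In that table, the walk for the class $c=a(x)$ visits $x_{j+1},\dots,x_t$. The chain is clean, so none of $x_{j+1},\dots,x_{t-1}$ equals $x_t$ or lies on another chain. Hence the first stored endpoint on the walk is $x_t$. No other chain ends at $x_t$, so the query regenerates this chain and finds $x$.
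\end{proof}

We next show that few points are left uncovered. The proof follows the chain analysis of \cite{Hel80,FN99}. The random classes supply the small collision probability that this analysis needs.

\begin{claim}\label{cl:cover}
A single table covers any fixed point $x$ with probability at least $1/(72t)$.
\end{claim}
\begin{proof}
Fix a chain $i$ and a position $j\in\{0,\dots,t-1\}$. Let $A$ be the event that chain $i$ has $x$ at position $j$ and has distinct labels. For $i'\ne i$, let $C_{i'}$ be the event that some label of chain $i'$ occurs on chain $i$. We estimate $\Pr[A]$ and $\Pr[A\cap C_{i'}]$, assuming at first that $g$ is uniformly random. Then $a$ and $r$ are independent uniformly random functions.

Let $X_0,\dots,X_t,X'_0,\dots,X'_t$ be uniform points of $\Z_n$, independent of each other and of $a$. Any fixed point $z$ shares its value of $f$ with at most $t-1$ other points, and each of these has the class of $z$ with probability $1/t$. So for each $X$ among these uniform points,
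\begin{equation}\label{eq:collision}
\Pr[\lambda(X)=\lambda(z)]\le\frac1n\left(1+\frac{t-1}{t}\right)\le\frac2n .
\end{equation}

Condition on $a$. A given sequence $x_0,\dots,x_t$ with distinct labels equals chain $i$ with probability exactly $n^{-(t+1)}$, since it prescribes the starting point and $t$ different values of $r$. Averaging over $a$, and applying \eqref{eq:collision} to each pair of positions, we get
\[
\Pr[A]=\Pr\big[X_j=x\text{ and }\lambda(X_0),\dots,\lambda(X_t)\text{ are distinct}\big]
\ge\frac1n\left(1-\binom{t+1}2\frac2n\right)\ge\frac7{8n}.
\]

Now suppose that $A$ and $C_{i'}$ both hold. Write $x'_0,\dots,x'_t$ for chain $i'$, and let $q$ be its first position whose label occurs on chain $i$. The labels of $x'_0,\dots,x'_{q-1}$ are distinct. Indeed, if positions $u<v<q$ had the same label, then $x'_{u+1}=x'_{v+1}$, and hence $x'_q=x'_{q-(v-u)}$, contrary to the choice of $q$. Thus $x_0,\dots,x_t,x'_0,\dots,x'_{q-1}$ all have different labels. Given $a$, any particular sequence $x_0,\dots,x_t,x'_0,\dots,x'_q$ with this property occurs with probability $n^{-(t+1)-(q+1)}$, just as for independent uniform points. By \eqref{eq:collision},
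\[
\Pr[A\cap C_{i'}]\le\sum_{q=0}^t\sum_{u=0}^t\Pr\big[X_j=x\text{ and }\lambda(X'_q)=\lambda(X_u)\big]\le\frac{2(t+1)^2}{n^2}.
\]

Each of the events $A$ and $A\cap C_{i'}$ is decided by at most $4(t+1)\le n^{1/8}$ evaluations of $g$. By Lemma~\ref{lm:hash}, passing to the actual $g$ changes each of these $m$ probabilities by at most $n^{-3}$. So the probability that chain $i$ is clean and has $x$ at position $j$ is at least
\[
\frac7{8n}-\frac{2m(t+1)^2}{n^2}-\frac m{n^3}\ \ge\ \frac7{8n}-\frac1{4n}-\frac1{8n}\ =\ \frac1{2n}.
\]
These events are disjoint for the $mt$ choices of $(i,j)$, because a point of a clean chain occurs nowhere else in the table. Finally, $m\ge n/(16(t+1)^2)\ge n/(36t^2)$. The table therefore covers $x$ with probability at least $mt/(2n)\ge1/(72t)$.
\end{proof}

The tables are independent, so a point is uncovered with probability at most $e^{-K/(72t)}\le1/t$. By Lemma~\ref{lm:markov}, each attempt of the preprocessing succeeds with probability at least $1/2$. The expected number of attempts is at most two.

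\subsection{Putting it All Together}\label{sec:together}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $t=\lceil2s\Lambda\log(2s\Lambda)\rceil$. Then $2\le t\le n^{1/10}$ for sufficiently large $n$, and $\log t=O(\log(2s\Lambda))$. The tree and the $L\le\Lambda$ listing structures take
\[
O(nL/t)+L\cdot O(n\log t/t)=O(n/s)
\]
words. They are built one after another, in $O(nL\log t\log n)$ expected time and $O(n)$ words of working space.

Claims~\ref{cl:correct} and~\ref{cl:list} show that counting and semigroup queries are answered correctly. By Claim~\ref{cl:calls}, a query makes $O(4^dL\log n)$ calls and lists at most $4^dL$ light nodes. Testing the points of one light node against $B$ takes $O(td)=O(t\log n)$ time. The total time is
\[
O(4^dL\cdot t^3\log t\log n)=O\big(4^ds^3\Lambda^4\log^4(2s\Lambda)\log n\big).
\]

For reporting, rule~2 outputs the points that pass the test. In rule~1, the schedule of $v$ ends with $d$. We follow $d$-children from $v$ down to the light nodes, which partition $P_v$, and list each of them. The light nodes listed in this way are disjoint subsets of $B$ with at least $t/3$ points each. If $k$ points are reported, there are at most $3k/t$ such nodes. They cost $O(kt^2\log t\log n)$ time in total, which is the stated bound.
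\end{proof}

Theorem~\ref{thm:linear} is the case $s=1$, since $\Lambda=O(\log^{d-1}n)$ for fixed $d$. Here and below, inputs of bounded size are simply scanned.

\begin{proof}[Proof of Corollary~\ref{cor:inplace}]
We use Munro's encoding of bits by the order within pairs \cite{Mun86}. Group the array cells into $\lfloor n/2\rfloor$ adjacent pairs. Give the lexicographically smaller point of pair $j$ the number $2j$, and the larger one the number $2j+1$. An unpaired last point gets the number $n-1$. This numbering does not change when a pair is swapped, and the point with a given number is found with $O(1)$ comparisons.

Build the counting index of Theorem~\ref{thm:main} for this numbering, with $s=C\log n$. It consists of $O(n/s)$ integers of $O(\log n)$ bits, so for a large enough constant $C$ it has at most $\lfloor n/2\rfloor$ bits. Put the smaller point of pair $j$ first if bit $j$ of the index is $0$, and last otherwise. Then discard the index.

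A word of the index can now be read in $O(\log n)$ time. We have $s\Lambda=O(\log^dn)$, and multiplying the bounds of Theorem~\ref{thm:main} by $O(\log n)$ gives the stated times. The scratch space is $O(t+\log n)=O(\log^dn\log\log n)$ words.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:highdim}]
Lemma~\ref{lm:entropy} gives $\Lambda\le2n^{h(\delta)}$. Since $h(\delta)\le h(1/100)<0.081<1/11$, Theorem~\ref{thm:main} applies with $s=1$ for large $n$. The query time is $O(n^{2\delta+4h(\delta)}\log^5n)$, and $h(\delta)=O(\delta\log(1/\delta))$.
\end{proof}

\section{Discussion and Future Work}
Linear space is compatible with polylogarithmic query time in every fixed dimension. Our exponent is large, however, and the structure is much slower than a range tree.

\paragraph{What would faster inversion give?}
We spend about $t^2$ evaluations on each point of a light node. Yao's lower bound \cite{Yao90} leaves room for about $t$, which Hellman \cite{Hel80} achieves for permutations. Listing at that rate would lower the exponent in Theorem~\ref{thm:linear} from $4d-3$ to $3d-2$.

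Conversely, $O(\log n)$ counting queries on the planar points $(x,f(x))$ invert an arbitrary function $f$. By Yao's bound, an index of $O(n/s)$ words therefore needs query time at least $s$, up to polylogarithmic factors. Our factor $s^3$ matches the Fiat--Naor tradeoff \cite{FN99}.

\paragraph{What is the right query time?}
For semigroup sums, our structure answers a query by adding stored sums and input weights, so it lies in the semigroup arithmetic model. In that model, Chazelle \cite{Cha90b} proved that with $O(n)$ stored sums over a faithful semigroup, some query needs $\Omega(\log^{d-1}n)$ terms. Among structures of this kind, the optimal query time with linear space is thus $\log^{\Theta(d)}n$ for fixed $d\ge2$. The best exponent lies between $d-1$ and $4d-3$, and we leave it open. We also do not achieve constant time per reported point.

\paragraph{What else follows?}
Standard reductions carry Theorem~\ref{thm:linear} to other problems in fixed dimension. We give two examples.

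The first is dynamic counting. Keep the inserted points and the deleted points in two separate collections, and subtract their counts. Maintain each collection by the logarithmic method of Bentley and Saxe \cite{BS80}, and rebuild everything when half of the inserted points have been deleted. Our preprocessing uses linear working space, so the total space stays $O(n)$. An update takes $O(\log^{d+1}n\log\log n)$ expected amortized time, and a query makes $O(\log n)$ static queries.

The second is exact nearest neighbor search under $\ell_1$ and $\ell_\infty$, by the usual reduction to range minima (see \cite{GBT84}). Within each of the $2^d$ orthants around a query $q$, the $\ell_1$ distance to a point $p$ is $\langle e,p\rangle-\langle e,q\rangle$ for a fixed sign vector $e$. So one range minimum query per orthant suffices. For $\ell_\infty$ and $d\ge2$, use the $2d$ cones in which a fixed coordinate, with a fixed sign, attains the distance. Each cone is defined by $2d-2$ inequalities with fixed normals, so it gives a range minimum query in $2d-2$ dimensions. With real arithmetic, both problems can therefore be solved with $O(n)$ space and polylogarithmic query time.

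\end{document}
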